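# Evaluating AND–OR trees is hard to approximate and PSPACE-complete

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of evaluating a Boolean function on independent random bits with the fewest expected tests. For read-once formulas (AND–OR trees), this problem has been studied since the 1970s and was not known to be NP-hard. We prove that its optimum is NP-hard to approximate within any constant factor, even with unit costs and the uniform distribution. Unless NP has quasipolynomial algorithms, it cannot be approximated within $(\log n)^c$ for some $c>0$. We also prove that the exact problem, which is polynomial at depth two, is PSPACE-complete at depth three. Finally, we prove that non-adaptive unit-cost evaluation of symmetric functions is NP-complete.

## 1. Introduction

In *stochastic Boolean function evaluation* we are given a function $f$ of $n$ independent bits. Each bit has a known probability of being 1 and a known testing cost. A strategy tests bits until their values determine $f$. An adaptive strategy is a decision tree, and $\mathrm{OPT}$ denotes the least expected cost of one. A non-adaptive strategy tests in a fixed order.

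A *read-once formula* is a tree of AND and OR gates in which each variable appears once. Its depth is the number of gate layers.

### Previous results

**Read-once formulas.** Optimal strategies can be computed in polynomial time at depth two [BU, GHJM]. The same holds at depth three when all variables have the same cost and the same probability [BU]. The best *non-adaptive* unit-cost strategy can be approximated within a factor of 8 [HHL].

For the general adaptive problem, no hardness result and no sublinear approximation were known. NP-hardness is listed as open in [HHL] and, in 2026, in [HPS]. Whether a constant-factor approximation exists is asked in [HKLW].

**Symmetric functions.** Duman Keles, Hellerstein, Marwaha, Musco and Yang [DHMMY] solved the non-adaptive unit-cost problem for the not-all-equal function. They asked whether the unit-cost problem is polynomial for all symmetric functions. Nielsen, Rohwedder and Schewior [NRS] gave a PTAS for the non-adaptive version and noted that NP-hardness was unknown. Hardness was known for a non-Boolean variant with an unbounded alphabet [BDHL].

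### New results

**Theorem 1.** For every constant $K$, it is NP-hard to approximate $\mathrm{OPT}$ within a factor $K$ for unit-cost read-once formulas. This holds under either of the following restrictions:

- the depth is at most seven;
- every variable has probability $1/2$.

In both cases there is $c>0$ such that no polynomial-time $(\log n)^c$-approximation exists unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.

Algorithms in this area usually output the next test rather than the value. The expected cost of such an algorithm lies in $[1,n]$ and can be estimated by sampling. So no polynomial-time strategy achieves a constant ratio unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

**Theorem 2.** For unit-cost read-once formulas of depth three, deciding whether $\mathrm{OPT}$ is at most a given rational is PSPACE-complete. Finding an optimal first test is PSPACE-hard.

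**Theorem 3.** For symmetric functions with unit costs, deciding whether some fixed order has expected cost at most a given rational is NP-complete. There is no FPTAS unless $\mathrm P=\mathrm{NP}$.

Theorem 3 answers the non-adaptive question of [DHMMY]. The three proofs are independent, and notation is local to each section.

## 2. Hardness of approximation

A read-once formula cannot use a variable in many constraints. We get around this by making most of its minterms too expensive to verify. The affordable minterms then behave like the terms of a general DNF.

We first reduce Label Cover to an abstract screening problem. We then realize that problem by a formula with costs, and finally remove the costs.

We use the PCP and parallel repetition theorems [ALMSS, Raz] in the following form. Given $0<\delta<1/2$ and a 3-CNF of size $N$, one can construct in time $N^{O(\log(1/\delta))}$:

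- a bipartite graph with edge set $E$ and no isolated vertices;
- an alphabet $\Sigma$ of size $k=(1/\delta)^{O(1)}$;
- a relation $\pi_e\subseteq\Sigma^2$ for each edge $e$.

If the CNF is satisfiable (YES), some labeling of the vertices satisfies every edge. Otherwise (NO), every labeling satisfies at most a $\delta$ fraction of the edges.

Fix an integer $h\ge4$ and put
$$\delta=h^{-4},\qquad \lambda=4hk^2,\qquad J=h\lambda^2,\qquad p=\lambda/J .$$

### 2.1 The screening problem

For each vertex $v$, label $a$ and $j\in\mathbb Z_J$, create a *signal* $x_{v,a,j}$. Under the true distribution $P$, the signals are independent bits of mean $p$.

An *item* is a pair $i=(e,s)\in E\times\mathbb Z_J$, so there are $m=|E|J$ items. If $e=(u,v)$, the signals of $i$ are the $t=2kJ$ signals at $u$ and $v$. The *links* of $i$ are the pairs
$$\{x_{u,a,j},\,x_{v,b,j+s}\},\qquad (a,b)\in\pi_e,\quad j\in\mathbb Z_J .$$
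Each signal lies in at most $k$ links of $i$.

The *planted distribution* $P_i$ is obtained by sampling from $P$, activating each link of $i$ independently with probability $1/J$, and overwriting both ends of every active link with 1. Its density with respect to $P$ is
$$W_i(x)=\sum_S w_{i,S}\prod_{x'\in S}x',\qquad w_{i,S}=p^{-|S|}\Pr[\text{the overwritten set is }S]. \tag{1}$$

A *screening strategy* adaptively reads signals and buys items. It may be randomized. With expectations taken under $P$, define
$$Q=\operatorname*{avg}_i\frac{\mathbb E[\#\text{ signals of }i\text{ read}]}{2J},\qquad
\beta=\operatorname*{avg}_iP(i\text{ bought}),$$
$$R=\operatorname*{avg}_i\mathbb E[\mathbf 1_{i\text{ bought}}W_i]=\operatorname*{avg}_iP_i(i\text{ bought}).$$

**Lemma 4.** In the YES case, some strategy has $Q=1$, $\beta\le1/h$ and $R\ge1/2$. In the NO case, every strategy has
$$R\le4h^{-1/2}(1+Q+h\beta).$$

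*Proof.* In the YES case, read at each vertex the $J$ signals of its label in a satisfying labeling. Each item then has exactly $J$ fully read links. Buy the item if one of them has both ends equal to 1. This gives $Q=1$, $\beta\le Jp^2=1/h$ and $R\ge1-(1-1/J)^J\ge1/2$.

In the NO case, the claimed inequality is linear, so we may assume the strategy is deterministic. Give an unread signal mass $\omega(x)=0$, and a read signal mass $\omega(x)=1/J+x/\lambda$. Put
$$F_i=\sum_{\text{signals }x\text{ of }i}\omega(x),\qquad
Z_i=J\sum_{\text{links }\{x,x'\}\text{ of }i}\omega(x)\omega(x').$$
Both quantities are nondecreasing in time. The *alarm* for $i$ sounds at the first moment when $i$ has been bought, or $F_i>h$, or $Z_i>1/h$. Let $A_i$ be the event that it sounds.

*Step 1: alarms are rare under $P$.* Each read adds expected mass $2/J$, so at the end $\operatorname{avg}_i\mathbb EF_i=4Q$.

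Fix an outcome and put $f_v(a)=\sum_j\omega(x_{v,a,j})$, using the final masses. For $e=(u,v)$, the quantity $F_{(e,s)}$ does not depend on $s$, and
$$\operatorname*{avg}_sZ_{(e,s)}=\sum_{(a,b)\in\pi_e}f_u(a)f_v(b).$$
Label each vertex with $\sum_af_v(a)\le h$ independently at random, giving label $a$ probability at least $f_v(a)/h$. Soundness yields
$$\operatorname*{avg}_i\mathbf 1[F_i\le h]\,Z_i\le\delta h^2=h^{-2}.$$
Two applications of Markov's inequality now give
$$\operatorname*{avg}_iP(A_i)\le\beta+(4Q+1)/h. \tag{2}$$

*Step 2: uncorrelated planting is hard to detect.* Define $P_i'$ like $P_i$, but give each link two independent activation coins, each of which overwrites only its own end. Under $P_i'$ the signals are independent. A signal of $i$ has mean $p+\Delta$ with $0\le\Delta\le k/J$.

Let $L$ be the likelihood ratio of $P_i'$ to $P$ for the transcript stopped at the alarm. It has one factor for each signal of $i$ that was read, so at most $hJ+1$ factors. Under $P$, each factor has conditional second moment
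$$1+\frac{\Delta^2}{p(1-p)}\le1+\frac1{2hJ}.$$
Hence $\mathbb EL^2<3$. By Cauchy–Schwarz, $P_i'(A_i)\le\sqrt{3P(A_i)}$.

*Step 3: the correlations rarely matter.* Couple runs under $P_i'$ and $P_i$ as follows. In the $P_i$ run, both ends of each link use the coin of the end that is read first.

The runs can first diverge only when the strategy reads a signal $x'$ linked to an already read signal $x$, and one of that link's two coins is 1. Given the $P_i'$ transcript, the coin at $x'$ is 1 with probability $1/J$. The coin at $x$ is 1 with probability at most $x/(Jp)=x/\lambda$. These bounds sum to $\omega(x)$.

So the probability of divergence in the stopped run is at most the expected sum of $\omega(x)$ over its fully read links, where $x$ is the end read first. The links completed before the last step contribute at most $1/h$, because $J\omega(x')\ge1$ and $Z_i\le1/h$ at that time. The last step contributes at most $2k/\lambda\le1/h$. Thus $P_i(A_i)\le P_i'(A_i)+2/h$.

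Buying $i$ implies $A_i$. By Steps 2 and 3, Jensen's inequality and (2),
$$R\le\frac2h+\sqrt{\frac3h(1+4Q+h\beta)}\le4h^{-1/2}(1+Q+h\beta).\qquad\square$$

### 2.2 Realizing screening by a formula

**Types and groups.** A *type* is a pair $\mu=(i,S)$ with $w_\mu>0$ in (1). There are $M\le m2^t$ types, and every $w_\mu$ is at most $w:=p^{-t}$.

Partition the signals $x_{v,a,j}$ into groups $1,\dots,t$ according to $a$, $j$ and the side of the bipartition containing $v$. Each set $S$ contains at most one signal from each group. Group 0 consists of a new variable $z_i$ for each item $i$.

For $\mu=(i,S)$, let $\mathrm{head}_0(\mu)=z_i$. For $g\ge1$, let $\mathrm{head}_g(\mu)$ be the signal of $S$ in group $g$, or the constant 1 if there is none.

**Profiles.** Assign the types codewords $c(\mu)\in\{\pm1\}^d$ with $d=O(\log M)$ and pairwise Hamming distance at least $d/4$. The greedy Gilbert–Varshamov construction does this in time polynomial in $M$.

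Put $D=2td+1$, and identify the integers $\ell=2,\dots,D$ with the triples $(g',b,\xi)\in[t]\times[d]\times\{\pm1\}$. Define
$$\nu_{g,\mu}(\ell)=\begin{cases}\xi c_b(\mu)&g=0,\\-\xi c_b(\mu)&g=g',\\0&\text{otherwise,}\end{cases}$$
and set $\nu_{g,\mu}(1)=\nu_{g,\mu}(D+1)=0$.

A *tuple* $(\mu_0,\dots,\mu_t)$ of types is *matched* if all its entries are equal. For a matched tuple, $\sum_g\nu_{g,\mu_g}(\ell)=0$ for every $\ell$. For any other tuple, this sum equals 2 for at least $d/4\ge D/(12t)$ values of $\ell$. Call these the *bad stages* of the tuple.

**The formula.** For each $g\in\{0,\dots,t\}$ and each type $\mu$, the *ticket* $T_{g,\mu}$ is an AND of $D+1$ new variables, called its stages $0,\dots,D$. Let
$$H=\bigwedge_{g=0}^t\ \bigvee_{y}\Big(y\wedge\bigvee_{\mu:\ \mathrm{head}_g(\mu)=y}T_{g,\mu}\Big),$$
where $y$ ranges over the heads that occur in group $g$. This formula is read-once. Each minterm consists of the tickets $T_{g,\mu_g}$ of one tuple, together with their heads.

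The costs and probabilities are as follows.

| Variable | Cost | Probability of 1 |
|---|---|---|
| signal at $v$ | $\deg v$ | $p$ |
| $z_i$ | $2h$ | $\zeta$ |
| stage 0 of $T_{0,\mu}$ | $2hw$ | $\eta w_\mu/w$ |
| stage 0 of $T_{g,\mu}$, $g\ge1$ | $2hw$ | $\eta$ |
| stage $\ell\ge1$ of $T_{g,\mu}$ | $C_\ell$ | $B^{-3-\nu_{g,\mu}(\ell)+\nu_{g,\mu}(\ell+1)}$ |

Let $\Lambda$ be the total cost of all signals and stage-0 variables. The parameters are
$$U=2m,\qquad B=7th,\qquad \zeta=\frac1{m\Lambda},\qquad \eta=\frac{\zeta}{hw(t+1)DM^{t+2}},$$
$$\sigma_\ell=B^{-3(t+1)(D+1-\ell)},\qquad \rho=\frac{m\zeta\eta^{t+1}\sigma_1}{w},\qquad C_\ell=\frac{U\sigma_\ell}{(t+1)D\rho}.$$

We use four consequences of these definitions.

- **(F1)** For $\ell\ge1$, all variables of stages $\ell,\dots,D$ in a tuple are true with probability $\sigma_\ell B^{-\sum_g\nu_{g,\mu_g}(\ell)}$. This equals $\sigma_\ell$ if the tuple is matched or $\ell=1$. It equals $\sigma_\ell/B^2$ at a bad stage.
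- **(F2)** For $\mu=(i,S)$, the variable $z_i$ and all $t+1$ tickets of type $\mu$ are true with probability $\rho w_\mu/m$.
- **(F3)** Let $X$ count the pairs consisting of a tuple whose tickets are all true and a ticket outside it whose stage 0 is true. Then
$$\mathbb EX\le M^{t+1}\eta^{t+1}\sigma_1\cdot(t+1)M\eta\le\rho/h.$$
- **(F4)** $C_1\ge2hw$ and $C_{\ell+1}\ge2C_\ell$.

In the next lemma, strategies may randomize and may stop at any time. A strategy *proves* $H$ if it finds that all variables of some minterm are true.

**Lemma 5.** In the YES case, some strategy has expected cost at most $4U$ and proves $H$ with probability at least $\rho/4$. In the NO case, a strategy of expected cost $\Gamma$ proves $H$ with probability at most
$$5h^{-1/2}\rho\,(1+\Gamma/U).$$

*Proof.* Interpret a test of $z_i$ as buying item $i$. The expected cost spent on signals and on the variables $z_i$ is then exactly $U(Q+h\beta)$.

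*YES case.* Run the strategy of Lemma 4, at expected cost at most $2U$. If some tested $z_i$ is true, test all signals and all stage-0 variables. This adds at most $m\zeta\Lambda=1$ in expectation.

Call $\mu=(i,S)$ *ready* if $i$ was bought and all heads and stage-0 variables of $\mu$ are true. By (1) and (F2), the expected number of ready types is $\rho R/\sigma_1$.

For each ready type, test its $t+1$ tickets together, stage by stage, until some stage fails. By (F1), stage $\ell$ is reached with probability $\sigma_1/\sigma_\ell$. The expected cost per ready type is therefore
$$\sum_{\ell=1}^D(t+1)C_\ell\,\sigma_1/\sigma_\ell=U\sigma_1/\rho .$$
The total expected cost is at most $2U+1+UR\le4U$.

Let $Y$ count the ready types that pass all stages. Then $\mathbb EY=\rho R\ge\rho/2$. If $Y\ge2$, then $X\ge Y$. Hence $\Pr[Y=1]\ge\mathbb EY-\mathbb EX\ge\rho/4$.

*NO case.* Regard all variables other than signals as internal randomness. The strategy becomes a screening strategy with $Q+h\beta\le\Gamma/U$. Every proof of $H$ falls under one of four cases.

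(a) *The tuple is matched, of type $\mu=(i,S)$, and $z_i$ is tested before every ticket variable of type $\mu$.* Condition on all signals and on the history just before the test of $z_i$. By (F2), this minterm is true with probability $(\rho w_\mu/m)\prod_{x\in S}x$. Summing over types and using (1) bounds this case by $\rho R$.

(b) *The tuple is matched, and one of its ticket variables is tested before $z_i$.* Just before the first such test, the minterm is true with probability at most $\rho w/m$. Each ticket variable belongs to one type and costs at least $2hw$. This case therefore has probability at most
$$\frac{\rho w}{m}\cdot\frac{\Gamma}{2hw}=\frac{\rho\Gamma}{hU}.$$

(c) *$X\ge1$.* By (F3), this has probability at most $\rho/h$.

(d) *The tickets whose stage 0 is true form exactly one tuple, and it is not matched.* Condition on such values of all stage-0 variables. Let $q$ be the conditional probability of proving $H$, and let $\Gamma'$ be the conditional expected cost.

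Let $E_\ell$ be the event that the strategy tests a variable of stage at least $\ell$ in this tuple. Just before the first such test, all these variables are untested. So (F1) gives $q\le\Pr(E_\ell)\sigma_\ell/B^2$ at every bad stage. By (F4), $\sum_\ell C_\ell\mathbf 1_{E_\ell}$ is at most twice the cost incurred. Summing over the bad stages,
$$\frac D{12t}\cdot\frac{qB^2U}{(t+1)D\rho}\le\sum_\ell C_\ell\Pr(E_\ell)\le2\Gamma'.$$
Since $B^2\ge24t(t+1)h$, we get $q\le\rho\Gamma'/(hU)$. Averaging bounds this case by $\rho\Gamma/(hU)$.

Add the four bounds, apply Lemma 4, and use $2/h\le h^{-1/2}$. $\square$

### 2.3 From proof probability to evaluation cost

Take $n_0$ copies $H_r$ of $H$ on disjoint variables, and let
$$F=\bigvee_{r=1}^{n_0}(u_r\wedge H_r).$$
Each $u_r$ is a new variable with cost 1 and probability $1/U$. The formula $F$ has depth six. All its costs are at least 1, and all its probabilities are at most $1/2$.

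We have $t=\mathrm{poly}(h)$ and $D=O(t\log M)$, so $1/\sigma_1=M^{\mathrm{poly}(h)}$. It follows that the size of $H$, its costs and $1/\rho$ are at most $N^{\mathrm{poly}(h)}$. Applying (F2) to a type with $S=\emptyset$ shows that $\Pr[H=1]\ge N^{-\mathrm{poly}(h)}$. We can therefore choose $n_0=N^{\mathrm{poly}(h)}$ so that
$$\Pr[F=1]\ge\tfrac12,\qquad \big(1-\tfrac{\rho}{4U}\big)^{n_0}\cdot(\text{total cost of }F)\le1.$$

*YES case.* Process the copies in turn. Test $u_r$ and, if it is true, run the strategy of Lemma 5 on $H_r$. Each attempt costs at most 5 in expectation and succeeds with probability at least $\rho/(4U)$. If every attempt fails, test everything. Thus
$$\mathrm{OPT}(F)\le20U/\rho+1\le21U/\rho.$$

*NO case.* Modify an optimal strategy so that it tests $u_r$ before first touching $H_r$. This at most doubles its cost. Let $a_r$ be the probability that $u_r$ is tested. Let $\Gamma_r$ be the expected cost spent in $H_r$, given that $u_r$ is tested and true.

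Under this conditioning, the other copies act as internal randomness for a strategy on $H_r$. A strategy must prove some $u_r\wedge H_r$ whenever $F=1$. By Lemma 5,
$$\frac12\le\sum_r\frac{a_r}U\cdot\frac{5\rho}{\sqrt h}\Big(1+\frac{\Gamma_r}U\Big)\le\frac{5\rho}{\sqrt h\,U}\cdot2\,\mathrm{OPT}(F).$$
So $\mathrm{OPT}(F)\ge\sqrt h\,U/(20\rho)$. The two cases differ by a factor of at least $\sqrt h/420$.

### 2.4 Unit costs and the uniform distribution

**Unit costs.** Round all costs up to integers, which changes the optimum by at most a factor of 2. Replace each variable $y$, of cost $C$ and probability $q\le1/2$, by an OR of unit-cost variables $y_1,\dots,y_C$ with
$$\Pr[y_j=1]=\frac1{C/q-j+1}\le\frac{2q}C .$$
The OR of the first $r$ of these is true with probability $rq/C$. In particular, the whole block is true with probability $q$, so the optimum does not increase. Since the probabilities increase with $j$, any set of at least $C/2$ variables in the block contains a 1 with probability at least $q/2$.

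Conversely, we can simulate any strategy for the new formula. For each block, draw a vector $b$ from the distribution of $(y_1,\dots,y_C)$ conditioned on being nonzero. Answer a test of $y_j$ by $yb_j$, and test $y$ only on first meeting an entry $b_j=1$. The answers have the correct distribution. Once the block's OR is determined, $y$ has been tested.

If at most $C/2$ entries of $b$ have been seen, all zero, then the next one is 1 with probability at most $(2q/C)/(q/2)=4/C$. Such a step has expected cost at most 4. If $y$ is tested after more than $C/2$ entries have been seen, charge its cost to those earlier tests, at most 2 each. The simulation thus loses at most a factor of 6.

This gives a gap of $\Omega(\sqrt h)$ for unit costs and depth seven.

**Uniform distribution.** Round each probability up to a multiple of $2^{-\lceil3\log_2n\rceil}$. This changes $\mathrm{OPT}\ge1$ by at most $1/n$.

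A bit with a dyadic probability is computed from fair bits by a formula $b_1\circ(b_2\circ(\cdots))$, where its binary digits determine each $\circ\in\{\wedge,\vee\}$. Replace every variable by such a formula. Each takes fewer than two expected tests to evaluate, so the optimum at most doubles.

The optimum also does not decrease. To simulate a new strategy, test the old variable when its subformula is first touched, and sample the fair bits conditioned on the result.

The whole reduction takes time $N^{\mathrm{poly}(h)}$ and has gap $\Omega(\sqrt h)$. A large constant $h$ gives NP-hardness of every constant factor. Taking $h=\lceil\log N\rceil$ gives $n=2^{\mathrm{polylog}\,N}$ and a gap larger than $(\log n)^c$ for some $c>0$. This proves Theorem 1. $\blacksquare$

## 3. PSPACE-completeness at depth three

Membership in PSPACE follows by evaluating the dynamic program over partial assignments depth first. All values have a common denominator of polynomial length.

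### 3.1 A game against nature

We reduce from a game against nature in the sense of [Pap]. Bits $y_1,\dots,y_m$ are set in order. Each is either a fair *coin* or a *choice* made by a player who sees the earlier bits. The bit $y_1$ is a choice.

We are given a list of *terms*, with repetitions allowed. Each term is a conjunction of two literals on distinct bits, and coins occur only unnegated. The player minimizes the expected number of true terms. Let $v_b$ be the value of the game after the move $y_1=b$.

**Lemma 6.** Given the game and $v_0$, it is PSPACE-hard to distinguish $v_1\le v_0-1/6$ from $v_1\ge v_0+1/6$.

*Proof.* PSPACE has public-coin interactive proofs [Sha]. So, for a circuit whose inputs are successive choices and coins, it is PSPACE-hard to distinguish optimal acceptance probability at least $2/3$ from at most $1/3$. Add a first choice $y_1$. Make the circuit output a fresh coin if $y_1=0$, and its old output otherwise.

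Write the circuit with AND gates and negations, and append a choice bit for each gate. For a gate $z=u\wedge v$, Rosenberg's penalty $uv-2uz-2vz+3z$ is 0 when $z$ is correct and at least 1 otherwise [Ros]. Add all the penalties to $1-\text{output}$. The result is a quadratic polynomial with polynomially bounded integer coefficients. Its minimum over the gate bits is the indicator of rejection.

Make this polynomial multilinear. Monomials involving only coins can be discarded, since they shift all values by a known constant. For a choice $y$, remove negative coefficients using $-yu=\bar yu-u$ and then $-y=\bar y-1$. Finally, replace each single literal $\ell$ by $\ell d+\ell\bar d$, where $d$ is a new choice. $\square$

We may assume that every bit occurs in some term.

### 3.2 The construction

For each term, create one shared *slot* and one private slot for each of its two literals. Give the slots distinct centres $5,10,15,\dots$. A *couple* of radius $r\in\{1,2\}$ in the slot with centre $z$ is the pair of weights $z\pm r$.

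Define lists of weights $\Omega_i^b$ for $b\in\{0,1\}$ as follows. For each occurrence of $y_i$ in a term, include two couples:

- one in the shared slot, of radius 1 if the literal is true at $y_i=b$, and of radius 2 otherwise;
- one in the literal's private slot, of the other radius.

If $y_i$ is a coin, use the list for $b=1$ for both values of $b$.

Sort each list as $w_1>w_2>\cdots$. The two lists of a bit have the same length, at least four, and the same sum. They also have the same value of $\sum_l l\,w_l$, because they use the same slots and have the same total radius.

Choose positive integers $L_m,\dots,L_1$ in turn, each as small as possible, such that $\theta_m\ge1$ and $\theta_i\ge\theta_{i+1}+1$. Here $\theta_i=L_i^2$ for a choice and $\theta_i=L_i^2/3$ for a coin. The $L_i$ are at most linear in $m$.

**In the rest of this section, $O(\cdot)$ hides a fixed polynomial in the size of the game.** Let $\varepsilon$ be a sufficiently small inverse polynomial.

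The *side* $B_i^b$ is an OR of new *rare* variables:

- one *leader*, of probability $\varepsilon^2L_i$;
- for each $w\in\Omega_i^b$, a *follower* of probability $\varepsilon^3w/L_i$.

For a choice, the *module* is $G_i=B_i^0\wedge B_i^1$. For a coin, it is $G_i=r_i\wedge B_i^0\wedge B_i^1$, where the *guard* $r_i$ has probability $1/2$. The formula is $f=\bigvee_iG_i$, with unit costs.

Let $P_i^b=\Pr[B_i^b=1]$. Let $T_i^b$ be the expected cost of evaluating $B_i^b$ in decreasing order of probability. To first order in the follower probabilities, both depend on the list only through its length, $\sum_l w_l$ and $\sum_l l\,w_l$. Hence
$$P_i^0-P_i^1=O(\varepsilon^6),\qquad T_i^0-T_i^1=O(\varepsilon^6). \tag{3}$$
Write $P_i=P_i^0=\varepsilon^2L_i+O(\varepsilon^3)$.

### 3.3 The form of an optimal strategy

For a partial assignment $s$, let $\phi_i(s)$ be the optimal expected cost of evaluating $G_i$ alone from $s$. Put $\Phi=\sum_i\phi_i$. Each $\phi_i$ is a supermartingale under any strategy, since free information cannot increase an optimal cost.

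The *regret* of a test is $1+\mathbb E\Phi(\text{after})-\Phi(\text{before})$, which is nonnegative. Every strategy for $f$ satisfies
$$\text{expected cost}=\Phi(\text{start})+\mathbb E[\text{total regret}]-\mathbb E\Phi(\text{end}). \tag{4}$$
Also, $0\le\Phi\le n$, and $\Phi(\text{end})=0$ whenever $f=0$.

A state is *quiet* if no rare variable has been found true. In quiet states, the *script* of a module is as follows. Test its guard, if any, and stop if the guard is 0. Then pick one side and test its variables in decreasing order of probability.

**Lemma 7.** While the state is quiet, every optimal strategy interleaves the scripts. Each scripted test has regret $O(\varepsilon^6)$.

*Proof.* In a quiet state, all rare variables are 0 with probability $1-O(\varepsilon^2)$. Suppose an undetermined module has $a$ and $a'$ untested variables on its two sides. Up to $O(\varepsilon^2)$, its potential is:

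- $\min(a,a')$, if its guard is absent or known to be 1;
- $1+\min(a,a')/2$, if its guard is untested and $a,a'\ge2$.

So the following tests have regret at least $1/2-O(\varepsilon^2)$: testing in a determined module, starting a module with a rare variable instead of its guard, and testing the strictly longer side when no guard is pending.

Consequently, once a side has been begun, an optimal strategy for $G_i$ alone stays on that side until it is determined. If that side is true, the strategy then evaluates the other side. Suppose the next variable $x$ is not the most likely remaining variable $x^*$ of its side. Exchanging $x$ and $x^*$ in the order saves at least $\Pr[x^*=1]-\Pr[x=1]\ge\varepsilon^3/L_i$.

Thus every first departure from a script has regret at least $\varepsilon^3/L_i$. Some test in each undetermined module has regret zero, so scripted tests of guards and followers have regret zero. Picking side $b$ costs $T_i^b+P_i^bT_i^{1-b}$, so by (3) either leader has regret $O(\varepsilon^6)$.

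From a quiet state, $f=1$ has probability $O(\varepsilon^4)$. Evaluating the modules optimally one at a time incurs no regret. By (4), an optimal test in a quiet state therefore has regret $O(\varepsilon^4)$. This excludes every departure from the scripts. $\square$

A *plan* is a rule for interleaving the scripts to completion, assuming that all rare variables are 0. It may depend on the guards seen so far. Each assignment to the guards determines a sequence of tests, called the *run*.

For a rare variable $x$ in module $i$, put $\mathrm{val}(x)=\Pr[x=1]\,P_i$. Define the gain of a plan by
$$\mathrm{gain}=\mathbb E\sum_{\text{rare }x\text{ in the run}}\mathrm{val}(x)\cdot\#\{\text{later tests in other modules}\}.$$

**Lemma 8.** The best strategy that follows a given plan in quiet states has expected cost $\Phi(\text{start})-\mathrm{gain}+O(\varepsilon^6)$.

*Proof.* Consider a node $s$ of the plan that tests a rare variable $x$ of module $i$. Let $\pi(s)$ be the probability that the run visits $s$, so $\sum_s\pi(s)\le n$. The real execution reaches $s$ and finds $x=1$ with probability
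$$\pi(s)\Pr[x=1]\,(1-O(\varepsilon^2)).$$

Condition on this event. Then $G_i$ is true with probability $P_i+O(\varepsilon^6)$. Some other module is true with probability $O(\varepsilon^4)$. If no other module is true, then
$$\Phi(\text{end})=\mathbf 1[G_i=1]\sum_{j\ne i}\phi_j(\text{end}).$$
The sum $\sum_{j\ne i}\phi_j$ remains a supermartingale when all variables of module $i$ are fixed. So the conditional expectation of $\Phi(\text{end})$ is at most
$$P_i\sum_{j\ne i}\phi_j(s)+O(\varepsilon^4).$$
This bound is attained up to $O(\varepsilon^4)$, with no further regret, by finishing $G_i$ and then evaluating the other modules one at a time.

Finally, $\sum_{j\ne i}\phi_j(s)$ is within $O(\varepsilon^2)$ of the expected number of later tests in other modules in the run. Sum over $s$, use $\Pr[x=1]=O(\varepsilon^2)$, and apply (4) and Lemma 7. $\square$

### 3.4 Optimal plans play the game

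Call the tests of guards and leaders *opening tests*. A run is *orderly* if it performs the openings of modules $1,\dots,m$ in that order before testing any follower. A plan is orderly if all its runs are.

**The leaders force the order.** The argument is a form of the prevailing-charge argument for Gittins indices [Web]. Let $\ell_i$ be the value of either leader of module $i$, and set $r_i=1$ for choices. The number of tests in each module depends only on its guard. So the leaders contribute a constant minus $\mathbb E\Delta$ to the gain, where
$$\Delta=\sum_{i:\,r_i=1}\ell_i\cdot\#\{\text{tests in other modules before the leader of }i\}.$$
Put $\tau_i=\ell_i$ for a choice and $\tau_i=\ell_i/3$ for a coin. Then $\tau_i=\varepsilon^4\theta_i+O(\varepsilon^5)$.

Consider a test in another module while opening $i$ is unfinished. Its conditional expected contribution to the $i$th term of $\Delta$ is at least $\tau_i$ times the expected number of remaining opening tests of $i$. There are three cases:

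- For a choice, both quantities equal $\ell_i$.
- For an untested guard, both equal $\ell_i/2=\frac32\tau_i$.
- For a guard known to be 1, they are $3\tau_i$ and $\tau_i$. This case does not occur in an orderly plan.

Therefore
$$\mathbb E\Delta\ge\mathbb E\sum_{\text{opening tests }x}\tau_{\mathrm{module}(x)}\cdot\#\{\text{earlier tests in other modules}\},$$
with equality for orderly plans.

For fixed guards, all orderly runs give the last sum the same value. Each pair of opening tests in different modules contributes the smaller $\tau$, and followers contribute nothing. Any other run has an inverted pair of opening tests, or a follower before an opening test. It thus gives a value larger by at least $\varepsilon^4/2$.

The followers contribute only $O(\varepsilon^5)$ to the gain on any run. Suppose a plan's run fails to be orderly with probability $q$. Making the plan orderly from its first deviation onward changes only those runs. It increases the gain by at least $q\varepsilon^4/4$.

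**The followers encode the terms.** The openings of an orderly plan are exactly a strategy in the game. A choice $y_i$ is the side picked, and a coin $y_i$ is the guard $r_i$.

A follower of weight $w$ has value $\varepsilon^5w+O(\varepsilon^6)$. Each pair of followers in different modules contributes the value of the earlier one. Testing the followers by decreasing weight respects the scripts, so their best total contribution is
$$\varepsilon^5\sum_{\text{pairs in different modules}}\max(w,w')+O(\varepsilon^6).$$

Two couples in different slots contribute four times the larger centre to this sum. Two couples with the same centre $z$ and radii $r,r'$ contribute $4z+2\max(r,r')$. Which slots a module occupies in the run depends only on its guard. Two couples of radius 1 share a slot exactly when the corresponding term is true. Hence the sum equals
$$(\text{a function of the coins})-2\cdot\#\{\text{true terms}\}.$$

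So the best orderly plan that starts on side $b$ of module 1 yields expected cost
$$\kappa+2\varepsilon^5v_b+O(\varepsilon^6),$$
where $\kappa$ does not depend on $b$. The constant $\kappa$ is computable in polynomial time. Indeed, the proof of Lemma 7 gives $\Phi(\text{start})$ explicitly, and every other expectation in $\kappa$ involves at most two guards.

Thus $\mathrm{OPT}=\kappa+2\varepsilon^5\min(v_0,v_1)+O(\varepsilon^6)$. Every optimal strategy starts with the leader of the side $B_1^b$ for which $v_b$ is smaller. Lemma 6 completes the proof of Theorem 2. $\blacksquare$

## 4. Symmetric functions

A symmetric function is given by its values on the weights $0,\dots,n$. Its *blocks* are the maximal intervals on which it is constant, and any partition into intervals can occur. With $s$ ones seen and $r$ bits untested, the function is determined exactly when $[s,s+r]$ lies in one block. The expected cost of an order is
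$$n-\sum_{r\ge1}\Pr[f\text{ is determined with }r\text{ bits untested}]. \tag{5}$$

Our instances have $m$ *special* bits, and all other bits are fair. For a given order, let $q_r$ be the probability of the $r$th bit from the end, and let $u_r=q_1+\dots+q_r$. Call an objective *admissible* if it has the form
$$\Psi=\text{const}+\sum_{r=1}^m\Big[A_r\big(u_r^2+q_1^2+\dots+q_r^2\big)+B_ru_r\Big].$$
We require the coefficients and the special probabilities to have polynomially bounded numerators and a polynomially bounded common denominator. Every linear function of $q_1,\dots,q_m$ with such coefficients is admissible.

### 4.1 Minimizing an admissible objective is NP-hard

Take an instance of Exact Cover by 3-Sets [GJ] with $3a$ elements and $a'\ge a$ triples, in which every element lies in some triple. Form a graph by joining a hub to each triple with an edge of weight 3, and each triple to its elements with edges of weight 1.

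We seek an orientation whose incoming weights meet the following targets: 1 at each element, 3 at each triple, and $3(a'-a)$ at the hub. A triple must receive either only its hub edge or only its three element edges. So such an orientation exists exactly when an exact cover exists.

Number the edges $e=1,\dots,m/2$, with weights $d_e$, and put $\gamma=1/(10m)$. Edge $e$ gets two special bits, with probabilities
$$\alpha_e=\tfrac12+4e\gamma,\qquad \alpha_e'=\alpha_e+d_e\gamma .$$
Assign the positions $1,\dots,m$, counted from the end, to the vertex–edge incidences, one vertex at a time. Let $e(r)$ be the edge of position $r$, and let $r_v$ be the largest position assigned to vertex $v$.

An order is *paired* if $q_r\in\{\alpha_{e(r)},\alpha'_{e(r)}\}$ for all $r\le m$. A paired order orients each edge toward the end that holds its larger probability. Define
$$\tau_v=\sum_{r\le r_v}\alpha_{e(r)}+\gamma\cdot(\text{sum of the targets of the vertices up to }v).$$
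The orientation meets all targets exactly when $u_{r_v}=\tau_v$ for every $v$. The objective
$$\Psi_0=\sum_v\Big[(u_{r_v}-\tau_v)^2+\sum_{r\le r_v}(q_r-\alpha_{e(r)})(q_r-\alpha'_{e(r)})\Big]$$
is admissible. On a paired order, it is 0 if the targets are met and at least $\gamma^2$ otherwise.

By the rearrangement inequality, the paired orders are exactly the maximizers of $S=\sum_{r\le m}e(r)q_r$. Every other order falls short by at least $\gamma$. Take $\Psi=\Psi_0+\Lambda(\max S-S)$ for a sufficiently large polynomial $\Lambda$. Then $\min\Psi=0$ if an exact cover exists, and $\min\Psi\ge\gamma^2$ otherwise.

### 4.2 Realizing an admissible objective

In this subsection, "const" denotes an efficiently computable number that does not depend on the order.

Use $2N+m$ fair bits, where $N$ is a large perfect square. Let $b(j)=4^{-N}\binom{2N}{N+j}$. For $r\le m$, the first $n-r$ bits include at least $2N$ fair bits. So the number of ones among them is $N+Z+Y_r$, where $Z$ has mass function $b$ and is independent of $Y_r\in[0,2m]$.

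Let $\mu$ be $m/2$ plus the sum of the special probabilities. Then
$$\mathbb EY_r=\mu-u_r,\qquad \mathbb EY_r^2=u_r^2+\sum_{l\le r}q_l^2-(2\mu+1)u_r+\text{const}.$$

For $1\le L\le m$ and $c\in\{0,1\}$, define
$$T_{L,c}=\sum_{r=1}^L\sum_{s=0}^{L-r}\mathbb E(Y_r-c-s)^2,$$
and put $T_{L,c}=0$ for $L\le0$. Expanding gives
$$T_{L,c}-2T_{L-1,c}+T_{L-2,c}=\mathbb EY_L^2-2c\,\mathbb EY_L-2\sum_{r<L}\mathbb EY_r+\text{const}.$$
So, up to constants, each $2\mathbb EY_r$ and each $\mathbb EY_r^2$ is an integer combination of the $T_{L,c}$ with polynomially bounded coefficients. We can therefore compute a representation
$$-D\Psi=\text{const}+\sum_{i=1}^I\sigma_iT_{L_i,c_i},\qquad \sigma_i\in\{\pm1\}, \tag{6}$$
where the positive integers $D$ and $I$ are polynomial in $m$ and independent of $N$.

We realize the two signs by placing blocks where $b$ is convex or concave. Its second difference is
$$b''(j):=b(j+1)-2b(j)+b(j-1)=b(j)\,\frac{4j^2-2N-2}{(N+1)^2-j^2}.$$
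Thus $-b''(0)$ and $b''(\sqrt N)$ are both positive and of order $N^{-3/2}$. Let $\kappa$ be half the smaller of the two.

The characteristic function of $Z$ is $\cos^{2N}(\theta/2)$, which is at most $e^{-N\theta^2/4}$ on $[-\pi,\pi]$. Fourier inversion gives
$$|b''(j+1)-b''(j)|\le\int|\theta|^3e^{-N\theta^2/4}\,d\theta=O(N^{-2}).$$
We can hence find integers $d_+,d_-\in[0,\sqrt N]$ with $b''(d_\pm)=\pm\kappa+O(N^{-2})$. The same bound shows that $0$, $d_+$ and $d_-$ are at pairwise distance $\Omega(\sqrt N)$.

For each $i$ in (6), put $j_i=d_{\sigma_i}+i(m+2)$ and create the two blocks
$$[\,N\pm j_i+c_i,\ N\pm j_i+c_i+L_i\,].$$
When $N$ is a large enough polynomial in $m$, all these intervals are disjoint and lie in $[0,n]$. Make every other weight a singleton block.

Write $H=c_i+s-Y_r$. Since $b$ is even, the $i$th pair of blocks contributes
$$\sum_{r=1}^{L_i}\sum_{s=0}^{L_i-r}\mathbb E\big[b(j_i+H)+b(j_i-H)\big]$$
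to the sum in (5). The bound on third differences gives
$$b(j+H)+b(j-H)=2b(j)+H^2b''(j)+O(|H|^3N^{-2}).$$
So this contribution equals $\text{const}+\kappa\sigma_iT_{L_i,c_i}+O(\mathrm{poly}(m)N^{-2})$. By (5) and (6), every order has expected cost
$$\text{const}+\kappa D\,\Psi+O(\mathrm{poly}(m)N^{-2}).$$

Since $\kappa=\Theta(N^{-3/2})$, a polynomially large $N$ makes the error smaller than $\kappa D\gamma^2/3$. This proves NP-hardness with an inverse-polynomial additive gap. Costs are at most $n$, so an FPTAS would detect the gap.

The cost of a given order is computable by dynamic programming over the number of ones seen, so the decision problem is in NP. This proves Theorem 3. $\blacksquare$

## 5. What remains open

The exponent $c$ in Theorem 1 is small, so an $O(\log n)$-approximation for read-once formulas is not excluded. Theorem 3 uses many blocks and a fixed order. It does not settle the adaptive problem for symmetric functions, or the conjecture of [DHMMY] that the non-adaptive unit-cost $k$-of-$n$ problem is polynomial.
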